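\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm, enumerate, a4wide, hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Boxes}{\mathsf{B}}
\newcommand{\Cone}{\mathsf{C}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\ssm}{\smallsetminus}
\newcommand{\defn}[1]{\emph{#1}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\trop}{trop}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Red}{Red}
\DeclareMathOperator{\Sch}{Sch}

\title{Pipe dreams, convex polytopes, and random flips}
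\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Brick polytopes provide a convex model for the acyclic $k$-triangulations of a polygon. We study a convex model of another kind, which accounts for all $k$-triangulations and, more generally, for the reduced pipe dreams of any permutation. The pipe dreams index the cells of a piecewise linear subdivision of a convex polytope, and the flips index its walls. We deduce that the flip graph on the reduced pipe dreams of any permutation has edge expansion at least~$1/(4d)$, where~$d$ is the number of elbows. In particular, random flips on the $k$-triangulations of the $(n+2k)$-gon mix in time~$O((kn)^5)$. We also obtain fully polynomial randomized approximation schemes for the values of any Schubert polynomial at positive points and for the number of reduced words of any permutation.
\end{abstract}

\maketitle

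\section*{Introduction}

The triangulations of a convex polygon and their flips enjoy three remarkable properties:
\begin{itemize}
\item they are the vertices and edges of a polytope, the associahedron~\cite{Loday};
\item they are the simplices and interior walls of a unimodular triangulation of a root polytope~\cite{GGP};
\item polynomially many random flips produce an almost uniform triangulation~\cite{MRS, MT, EF}.
\end{itemize}
One would like to extend these properties to the \defn{$k$-triangulations} of the $(n+2k)$-gon, the maximal sets of diagonals without $k+1$ mutually crossing ones. These are in bijection with the reduced pipe dreams of a specific permutation~\cite{PP, Stump, SS}, called \defn{$(k,n)$-twists} by V.~Pilaud~\cite{Pilaud}. He showed that the lattice, polytope and Hopf algebra attached to triangulations all extend to the \emph{acyclic} twists, which are the vertices of a brick polytope~\cite{PS}. The flip graph on all twists is much less understood. Realizations as polytopes or fans have been published only for special parameters~\cite{BCL, CRS}, or for restricted classes of subword complexes~\cite{BGS, Li}. We know of no earlier polynomial bound on the mixing time of flips for any~$k \ge 2$.

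The reduced pipe dreams of an arbitrary permutation~$w$ give the monomials of its Schubert polynomial~\cite{BergeronBilley, FK}. Special families, including twists~\cite{SS}, can be counted and sampled through non-intersecting lattice paths, for which rapidly mixing chains are available~\cite{LRS}. For general~$w$, we know of no earlier polynomial algorithm to sample or approximately count the pipe dreams of~$w$, or its reduced words.

This paper proves the third property above, and a piecewise linear version of the second, for every permutation. Our main result (Theorem~\ref{theo:expansion}) implies that for any~$w \in \fS_m$ and any set~$X$ containing at most half of the reduced pipe dreams of~$w$,
\[
\#\{\text{flips leaving } X\} \; \ge \; \frac{|X|}{4d}, \qquad \text{where } d = \binom{m}{2} - \ell(w).
\]
For $k$-triangulations of the $(n+2k)$-gon, we can take~$d = kn$. The theorem also covers the weights of double Schubert polynomials. It fails for general weights and for general subword complexes (Remark~\ref{rem:bottleneck}). We do not decide the first property: our cells are only piecewise linear images of simplices.

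The first part of the paper proves this inequality. Section~\ref{sec:combinatorics} attaches an orthant to each pipe dream of~$w$ and describes the union of these orthants by piecewise linear equations. Section~\ref{sec:algebra} attaches a piecewise linear system of coordinates to each maximal chain of the weak order. In Section~\ref{sec:geometry}, we choose a chain through~$w$, so that the union of orthants becomes a convex cone, and we apply an isoperimetric inequality.

Several ideas are borrowed. The coordinates of Section~\ref{sec:algebra} and the Laurent property used there are due to A.~Berenstein, S.~Fomin and A.~Zelevinsky~\cite{BFZ}. The convex cone is an elementary counterpart of the known polyhedral descriptions of Demazure crystals and Schubert varieties~\cite{Littelmann, BZ, KoganMiller, NaitoSagaki}. We include short proofs of all that we use from this theory. Deriving expansion from the isoperimetry of a triangulated polytope goes back to A.~Karzanov and L.~Khachiyan~\cite{KK}, and the inequality that we apply is due to L.~Lov\'asz~\cite{Lovasz}. The new point is that the original coordinates are second differences of non-negative concave functions of the new ones. This controls the bent walls in the cross-ratio distance, with no loss from the distortion of the change of coordinates.

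The second part contains three applications. Section~\ref{sec:mixing} bounds the mixing time of random flips. Section~\ref{sec:Schubert} approximates Schubert polynomials in polynomial time. Section~\ref{sec:words} samples and approximately counts reduced words.

\part{Pipe dreams: combinatorics, algebra, and geometry}

\section{Combinatorics of pipe dreams}
\label{sec:combinatorics}

\subsection{Pipe dreams and flips}

Fix~$m \ge 2$ and set~$N := \binom{m}{2}$. We consider the triangular shape
\[
\Boxes := \{(i,j) \mid i,j \ge 1, \; i+j \le m\},
\]
where the row index~$i$ grows southwards and the column index~$j$ grows eastwards. The box~$(i,j)$ is labeled by the simple transposition~$s_{i+j-1}$. We always read the rows from bottom to top, and each row from left to right. If the labels of~$Z \subseteq \Boxes$ are~$s_{p_1}, \dots, s_{p_r}$ in this order, we set~$\pi(Z) := s_{p_r} \cdots s_{p_1}$. We write~$\ell(w)$ for the length of~$w \in \fS_m$, $w_\circ$ for the longest permutation, and~$w[k]$ for the set~$\{w(1), \dots, w(k)\}$.

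\begin{definition}[\cite{BergeronBilley, KM}]
A (reduced) \defn{pipe dream} of~$w \in \fS_m$ is a set~$P \subseteq \Boxes$ such that~$\pi(P) = w$ and~$|P| = \ell(w)$. The boxes of~$P$ are its \defn{crosses}, and the remaining~$d := N - \ell(w)$ boxes are its \defn{elbows}. We let~$\Pi(w)$ be the set of pipe dreams of~$w$. Two pipe dreams~$P, P' \in \Pi(w)$ differ by a \defn{flip} if~$|P' \ssm P| = 1$.
\end{definition}

In the usual picture, the pipe entering row~$i$ leaves through column~$w(i)$, and two pipes cross at most once. A flip exchanges an elbow with the crossing of the same two pipes. In particular, each elbow takes part in at most one flip~\cite{KM}. We call it \defn{flippable} if it takes part in one. For~$X \subseteq \Pi(w)$, we denote by~$\partial X$ the set of flips between~$X$ and its complement.

\begin{example}[Twists and multitriangulations]
\label{exm:twists}
For~$v \in \fS_n$, consider
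\[
v^{(k)} := [k, k-1, \dots, 1, \, k+v(1), \dots, k+v(n)] \in \fS_{n+k}.
\]
Its pipe dreams contain all boxes labeled by~$s_1, \dots, s_{k-1}$ and none labeled by~$s_k$. When~$v$ is the longest permutation, erasing the forced crosses and appending~$k$ trivial pipes gives the $(k,n)$-twists of~\cite{Pilaud}. The flip graph on~$\Pi(v^{(k)})$ is then the flip graph on the $k$-triangulations of the $(n+2k)$-gon~\cite{PP, Stump}, and~$d = kn$.
\end{example}

\begin{example}[Lattice paths]
\label{exm:paths}
Let~$w = [1, q+1, \dots, q+p-1, 2, \dots, q, p+q]$. Its pipe dreams are the complements in~$[p] \times [q]$ of the paths from~$(1,1)$ to~$(p,q)$ with south and east steps~\cite{SS}. A flip switches a corner of the path.
\end{example}

\subsection{Weights}

Positive weights~$c = (c_b)_{b \in \Boxes}$ define a partition function and a probability measure on~$\Pi(w)$ by
\[
Z(w,c) := \sum_{P \in \Pi(w)} \prod_{b \in P} c_b
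\qquad\text{and}\qquad
\Prob(P) := \frac{1}{Z(w,c)} \prod_{b \in P} c_b.
\]

\begin{definition}
Positive weights~$c$ are \defn{Monge} if~$c_{i,j} + c_{i+1,j+1} \le c_{i+1,j} + c_{i,j+1}$ for all~$(i,j) \in \Boxes$ with~$i+j < m$, where~$c$ is extended by zero outside~$\Boxes$.
\end{definition}

\begin{example}[Schubert polynomials]
\label{exm:Schubert}
If~$x_i > 0$ and~$y_j \ge 0$, the weights~$c_{i,j} = x_i + y_j$ are Monge, and~$Z(w,c)$ is the double Schubert polynomial~$\Sch_w(x; -y)$, see~\cite{FK}. In particular, constant weights are Monge.
\end{example}

\subsection{Routes}

Place tokens on the first~$k$ of the positions~$1, \dots, m$, and read the boxes of~$\Boxes$. At a box labeled~$s_p$, we are allowed to move a token from~$p$ to~$p+1$, provided that~$p+1$ is empty. For a $k$-subset~$S$ of~$[m]$, an \defn{$S$-route} is the set of boxes at which a move is made, in a play that ends with the tokens on~$S$.

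We need two standard facts on the Bruhat order. First, for any~$Z \subseteq \Boxes$, the permutations~$\pi(Y)$ with~$Y \subseteq Z$ form a lower Bruhat interval~$[e, \delta(Z)]$, and each of them has a pipe dream contained in~$Z$, see~\cite[Section~3]{KM}. Second, $v \le w$ if and only if~$v[k] \le w[k]$ for all~$k$, where sets are sorted and compared entrywise~\cite[Section~2.6]{BjornerBrenti}.

\begin{lemma}
\label{lem:routes}
A set~$Z \subseteq \Boxes$ contains a pipe dream of~$w$ if and only if it contains a $w[k]$-route for every~$k$.
\end{lemma}

\begin{proof}
Let~$P \in \Pi(w)$ be contained in~$Z$, and follow the positions of its first~$k$ pipes. At a cross labeled~$s_p$, the two pipes have not crossed before, so the smaller one goes from~$p$ to~$p+1$. The set of positions of the first~$k$ pipes thus either stays the same or undergoes a legal move. Hence~$P$ contains a $w[k]$-route.

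Conversely, a $w[k]$-route~$Y \subseteq Z$ satisfies~$w[k] = \pi(Y)[k] \le \delta(Z)[k]$. If there is one for every~$k$, then~$w \le \delta(Z)$, so that~$Z$ contains a pipe dream of~$w$.
\end{proof}

Since~$\delta(\Boxes) = w_\circ$, every set~$S$ has a route. For intervals it is unique.

\begin{lemma}
\label{lem:rectangle}
For~$(i,j) \in \Boxes$, the only $\{j+1, \dots, j+i\}$-route is the rectangle~$[i] \times [j]$.
\end{lemma}

\begin{proof}
The tokens keep their order, so each moves~$j$ times. We show by induction that the $r$th token uses the boxes~$(r,1), \dots, (r,j)$. Its first move needs the label~$s_r$, so it moves only in the rows~$1, \dots, r$. This settles~$r = 1$. If the $(r-1)$st token uses the first~$j$ boxes of row~$r-1$, then the positions~$r, \dots, r+j-1$ are empty when we start reading this row. The $r$th token has then already arrived, so all its moves were made in row~$r$.
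\end{proof}

For~$a \in \R^\Boxes$, $S \subseteq [m]$ and~$(i,j) \in \Boxes$, define
\[
\mu_S(a) := \min_{Y \text{ an $S$-route}} \; \sum_{b \in Y} a_b
\qquad\text{and}\qquad
g_{i,j}(a) := \sum_{b \in [i] \times [j]} a_b.
\]
We have~$\mu_{[k]} = 0$, and~$g_{i,j} = \mu_{\{j+1, \dots, j+i\}}$ by Lemma~\ref{lem:rectangle}. With~$g_{i,0} = g_{0,j} = 0$, we also have
\begin{equation}
\label{eq:difference}
a_{i,j} = g_{i,j}(a) + g_{i-1,j-1}(a) - g_{i-1,j}(a) - g_{i,j-1}(a).
\end{equation}

\begin{definition}
The \defn{orthant} of a pipe dream~$P$ is~$\Cone(P) := \{a \in \R_{\ge 0}^\Boxes \mid a_b = 0 \text{ for all } b \in P\}$. We denote by~$\Cone(w)$ the union of the orthants of all pipe dreams of~$w$.
\end{definition}

These orthants have dimension~$d$, and two of them share a facet precisely when the pipe dreams differ by a flip. Applying Lemma~\ref{lem:routes} to the zero set of~$a$ gives equations for their union.

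\begin{corollary}
\label{coro:equations}
$\Cone(w) = \{a \in \R_{\ge 0}^\Boxes \mid \mu_{w[k]}(a) = 0 \text{ for all } k\}$. Moreover, $\Cone(w) \subseteq \Cone(v)$ whenever~$v \le w$.
\end{corollary}

\section{Algebra of routes}
\label{sec:algebra}

\subsection{Flag minors}

Take a variable~$t_b$ for each box. To a box~$b$ labeled~$s_p$ associate the $m \times m$ elementary matrix~$I + t_b E_{p,p+1}$, and let~$U$ be the product of these matrices in reading order. It is upper unitriangular, and~$U_{p,p+1}$ is the sum of the variables of the boxes labeled~$s_p$. For~$S \subseteq [m]$, let~$\Delta_S$ be the minor of~$U$ on the first~$|S|$ rows and the columns in~$S$, with~$\Delta_\varnothing = 1$.

Multiplying on the right by~$I + tE_{p,p+1}$ adds~$t \, \Delta_{s_p(S)}$ to~$\Delta_S$ if~$p+1 \in S$ and~$p \notin S$, and does not affect~$\Delta_S$ otherwise. Therefore
\[
\Delta_S = \sum_{Y \text{ an $S$-route}} \; \prod_{b \in Y} t_b \; \ne \; 0.
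\]
For a non-zero polynomial~$F(t)$ with non-negative coefficients, let~$\trop F(a)$ be the minimum of~$\langle \eta, a \rangle$ over the exponents~$\eta$ of its monomials. Thus~$\trop \Delta_S = \mu_S$. We abbreviate~$S \cup \{x\}$ to~$Sx$. For~$x < y < z$ outside~$S$, the Pl\"ucker relation~$\Delta_{Sy} \Delta_{Sxz} = \Delta_{Sx} \Delta_{Syz} + \Delta_{Sz} \Delta_{Sxy}$ gives
\begin{equation}
\label{eq:Plucker}
\mu_{Sy} + \mu_{Sxz} = \min(\mu_{Sx} + \mu_{Syz}, \; \mu_{Sz} + \mu_{Sxy}).
\end{equation}

\subsection{Maximal chains of the weak order}

Let~$\gamma = (v_0, \dots, v_N)$ be a maximal chain of the right weak order, so that~$v_0 = e$, $v_N = w_\circ$ and~$v_p = v_{p-1} s_{k_p}$. Its \defn{chamber sets} are the sets~$S_p := v_p[k_p]$ for~$p \in [N]$. Note that each set~$v_p[k]$ is either~$[k]$ or one of~$S_1, \dots, S_p$. We define
\[
\Phi_\gamma : \R^\Boxes \to \R^N, \qquad a \mapsto \big( \mu_{S_1}(a), \dots, \mu_{S_N}(a) \big).
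\]
Call a homeomorphism \defn{piecewise unimodular} if its source is covered by finitely many polyhedral cones, on each of which it is given by a matrix of~$\mathrm{GL}_N(\Z)$.

\begin{proposition}[see~\cite{BFZ}]
\label{prop:unimodular}
The map~$\Phi_\gamma$ is a piecewise unimodular homeomorphism.
\end{proposition}

\begin{proof}
Consider first the chain which carries the value~$1$ to the right end, then the value~$2$ next to it, and so on. Its word is~$(s_1 \cdots s_{m-1})(s_1 \cdots s_{m-2}) \cdots (s_1)$, and its chamber sets are the intervals~$\{j+1, \dots, j+i\}$ for~$(i,j) \in \Boxes$. Its map is thus~$a \mapsto (g_b(a))_b$, which is linear and unimodular by~\eqref{eq:difference}.

The word of any chain can be brought to this one as follows. The value~$1$ is moved by letters~$s_1, \dots, s_{m-1}$, in this order. By commutations, send to the front all letters acting to the right of the value~$1$, and to the back all those acting to its left. Then bring the factor~$s_1 \cdots s_{m-1}$ to the front using~$s_q (s_1 \cdots s_{m-1}) = (s_1 \cdots s_{m-1}) s_{q-1}$, which costs one braid move each time, and conclude by induction on~$m$. At most~$\binom{m}{3}$ braid moves are used.

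A commutation only exchanges two chamber sets. A braid move reverses three values~$x < y < z$ preceded by a set~$S$, and trades the chamber sets~$Sy, Syz, Sz$ for~$Sxz, Sz, Syz$. Each of~$Sx$ and~$Sxy$ is an initial interval or an earlier chamber set. By~\eqref{eq:Plucker}, up to a permutation of the coordinates, the braid move therefore replaces a coordinate~$u$ by~$\min(\lambda, \lambda') - u$, where each of~$\lambda, \lambda'$ is a sum of at most two other coordinates. This is a piecewise unimodular involution.
\end{proof}

\subsection{Concavity}

Let~$A_\gamma$ be the subring of~$\mathbb{Q}(t)$ generated by~$\Delta_{S_1}^{\pm 1}, \dots, \Delta_{S_N}^{\pm 1}$.

\begin{lemma}[see~\cite{BFZ}]
\label{lem:Laurent}
All entries of~$U$ belong to~$A_\gamma$.
\end{lemma}

\begin{proof}
Denote by~$u_1, \dots, u_m$ the columns of~$U$. For~$\varnothing \ne T \subseteq [m]$, let~$f_T$ be the unique vector in the span of~$(u_x)_{x \in T}$ whose first~$|T|$ coordinates are~$0, \dots, 0, 1$. The vectors~$f_{[k]}$ form the standard basis. By Cramer's rule, the coefficient of~$u_x$ in~$f_{Sx}$ is~$\pm \Delta_S / \Delta_{Sx}$.

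Suppose that the $p$th step of~$\gamma$ exchanges the values~$x < y$ preceded by the set~$S$. The vector~$f_{Sy} - f_{Sx}$ lies in the span of the columns indexed by~$Sxy$, and its first~$|S|+1$ coordinates vanish. Hence~$f_{Sy} = f_{Sx} + \tau f_{Sxy}$ for some scalar~$\tau$. Computing in two ways the top minor of the vectors~$(u_s)_{s \in S}, f_{Sx}, f_{Sy}$, we obtain
\[
\tau \, \Delta_S = \pm \frac{\Delta_S^2 \, \Delta_{Sxy}}{\Delta_{Sx} \, \Delta_{Sy}},
\]
so that~$\tau \in A_\gamma$. By induction on~$p$, all vectors~$f_{v_p[k]}$ have their entries in~$A_\gamma$.

In particular, so does the matrix~$M$ with columns~$f_{w_\circ[1]}, \dots, f_{w_\circ[m]}$. Let~$J$ be the permutation matrix of~$w_\circ$. Then~$M = UJG$, where~$G$ is upper triangular with diagonal entries~$\pm \Delta_{w_\circ[k-1]} / \Delta_{w_\circ[k]}$, which are units of~$A_\gamma$. Thus~$JM = (JUJ) \, G$ is the LU factorization of~$JM$. Gaussian elimination computes it by dividing only by the diagonal entries of~$G$. The entries of~$JUJ$ therefore lie in~$A_\gamma$.
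\end{proof}

\begin{proposition}
\label{prop:concave}
Let~$F(t) \ne 0$ have non-negative coefficients and be an integer polynomial in the entries of~$U$. Then~$\trop F \circ \Phi_\gamma^{-1}$ is a minimum of finitely many linear forms.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:Laurent}, we can write~$F = \sum_{\eta \in H} \kappa_\eta \prod_p \Delta_{S_p}^{\eta_p}$ with a finite set~$H \subset \Z^N$ and non-zero integers~$\kappa_\eta$. Substitute~$t_b = \varepsilon^{a_b}$ and let~$\varepsilon \to 0^+$. The term indexed by~$\eta$ is asymptotic to a non-zero multiple of~$\varepsilon^{\langle \eta, \Phi_\gamma(a) \rangle}$. When these exponents are distinct, we get
\[
\trop F(a) = \min_{\eta \in H} \langle \eta, \Phi_\gamma(a) \rangle.
\]
They are distinct on a dense set by Proposition~\ref{prop:unimodular}, and both sides are continuous.
\end{proof}

\section{Geometry of pipe dreams}
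\label{sec:geometry}

From now on we assume that~$w \ne w_\circ$, so that~$d \ge 1$.

\subsection{A convex model}

We equip each orthant~$\Cone(P)$ with its $d$-dimensional Lebesgue measure.

\begin{theorem}
\label{theo:model}
There exist a $d$-dimensional convex polyhedral cone~$\K(w) \subseteq \R^d$ and a piecewise linear homeomorphism~$\Psi : \K(w) \to \Cone(w)$ such that:
\begin{enumerate}[(i)]
\item $\Psi$ preserves volumes;
\item $g_b \circ \Psi$ is concave and non-negative for every box~$b$;
\item $\langle c, \Psi(\cdot) \rangle$ is convex for all Monge weights~$c$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let~$\ell = \ell(w)$, choose a maximal chain~$\gamma$ with~$v_\ell = w$, and write~$\Phi = \Phi_\gamma$. A vector~$a$ is non-negative if and only if~$\trop U_{p,p+1}(a) \ge 0$ for all~$p$. Hence~$\Phi(\R_{\ge 0}^\Boxes)$ is a convex polyhedral cone by Proposition~\ref{prop:concave}.

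If~$a \in \Cone(w)$, then~$a \in \Cone(v_p)$ for~$p \le \ell$, so the first~$\ell$ coordinates of~$\Phi(a)$ vanish by Corollary~\ref{coro:equations}. Conversely, if~$a$ is non-negative and these coordinates vanish, then~$\mu_{w[k]}(a) = 0$ for all~$k$, so~$a \in \Cone(w)$. Therefore
\[
\K(w) := \Phi(\Cone(w)) = \Phi(\R_{\ge 0}^\Boxes) \cap \big( \{0\}^\ell \times \R^d \big)
\]
is a convex polyhedral cone of~$\R^d$. We let~$\Psi$ be the restriction of~$\Phi^{-1}$ to this cone.

Each orthant~$\Cone(P)$ is covered by finitely many $d$-dimensional cones on which~$\Phi$ is given by a matrix of~$\mathrm{GL}_N(\Z)$. Such a matrix sends~$\R^{\Boxes \ssm P}$ onto~$\R^d$, and thus~$\Z^{\Boxes \ssm P}$ onto~$\Z^d$. This proves~(i) and gives the dimension of~$\K(w)$. Point~(ii) is Proposition~\ref{prop:concave} for the minors of Lemma~\ref{lem:rectangle}. For~(iii), Equation~\eqref{eq:difference} yields
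\[
\langle c, a \rangle = \sum_{(i,j) \in \Boxes} \big( c_{i,j} + c_{i+1,j+1} - c_{i+1,j} - c_{i,j+1} \big) \, g_{i,j}(a).
\]
When~$i+j < m$, the coefficient is non-positive and~$g_{i,j} \circ \Psi$ is concave. When~$i+j = m$, the function~$g_{i,j} = \mu_{w_\circ[i]}$ is a coordinate of~$\Phi$, so~$g_{i,j} \circ \Psi$ is linear.
\end{proof}

\begin{corollary}
\label{coro:volume}
For Monge weights~$c$, the set~$\K(w,c) := \{x \in \K(w) \mid \langle c, \Psi(x) \rangle \le 1\}$ is a convex polytope, and
\[
Z(w,c) = d! \, \vol \K(w,c) \, \prod_{b \in \Boxes} c_b.
\]
It is the union of the \defn{cells}~$\K(w,c) \cap \Psi^{-1}(\Cone(P))$ for~$P \in \Pi(w)$. Distinct cells meet in a null set, and the cell of~$P$ occupies a proportion~$\Prob(P)$ of the volume.
\end{corollary}

\begin{proof}
The map~$\Psi$ sends the cell of~$P$ to the simplex~$\{a \in \Cone(P) \mid \langle c, a \rangle \le 1\}$, which is compact and has volume~$\frac{1}{d!} \prod_{b \notin P} c_b^{-1}$. The statement then follows from Theorem~\ref{theo:model}.
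\end{proof}

\begin{example}[Root polytope]
For triangulations, $w = [1, n+1, n, \dots, 2]$ and the last~$n$ coordinates of~$\Phi$ are the linear forms~$g_{p,n+1-p}$. They send the basis vector of the box~$(i,j)$ to the indicator vector of the interval~$\{i, \dots, n+1-j\}$. With unit weights, we recover the triangulated root polytope of~\cite{GGP}. For~$n = 2$, this is a square cut along a diagonal, with~$g_{1,1} \circ \Psi(x) = \min(x_1, x_2)$ and~$\langle c, \Psi(x) \rangle = \max(x_1, x_2)$.
\end{example}

\subsection{The cross-ratio distance}

Let~$x \ne y$ be interior points of a convex body~$K$, and let~$p, q$ be the ends of the chord through them, in the order~$p, x, y, q$. Their \defn{cross-ratio distance} is
\[
\dist_K(x,y) := \frac{|x-y| \, |p-q|}{|p-x| \, |y-q|}.
\]

\begin{theorem}[\cite{Lovasz}, see also~\cite{LV}]
\label{theo:Lovasz}
Let~$X_1, X_2$ be disjoint measurable subsets of the interior of a convex body~$K$, such that~$\dist_K(x,y) \ge \theta$ for all~$x \in X_1$ and~$y \in X_2$. Then
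\[
\vol \big( K \ssm (X_1 \cup X_2) \big) \ge \theta \, \frac{\vol X_1 \, \vol X_2}{\vol K}.
\]
\end{theorem}

The next lemma connects this distance to the boxes of the pipe dreams.

\begin{lemma}
\label{lem:Lipschitz}
Let~$x \ne y$ be interior points of~$K = \K(w,c)$, and let~$a = \Psi(x)$ and~$a' = \Psi(y)$. For every box~$b$,
\[
a_b - a'_b \le 2 \, \dist_K(x,y) \, g_b(a).
\]
\end{lemma}

\begin{proof}
Set~$\alpha = |x-y|/|p-x|$ and~$\beta = |x-y|/|y-q|$, so that~$\dist_K(x,y) = \alpha + \beta + \alpha\beta$. We have~$x = (y + \alpha p)/(1+\alpha)$ and~$y = (x + \beta q)/(1+\beta)$. A non-negative concave function~$h$ on~$K$ thus satisfies~$h(x) \ge h(y)/(1+\alpha)$ and~$h(y) \ge h(x)/(1+\beta)$, whence
\[
-\alpha \, h(x) \le h(x) - h(y) \le \beta \, h(x).
\]
By Theorem~\ref{theo:model}\,(ii), this applies to the four terms of~\eqref{eq:difference}. Two of them have a plus sign and two have a minus sign. Each is at most~$g_b(a)$ at the point~$a$, since~$a$ is non-negative. Hence~$a_b - a'_b \le 2(\alpha + \beta) \, g_b(a)$.
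\end{proof}

\subsection{Expansion of the flip graph}

Assume that~$w$ has at least two pipe dreams. Its flip graph is connected~\cite{KM}, so flippable elbows exist. We define
\[
\rho := \max_{P, \, b} \; \sum_{f} \frac{c_b}{c_f},
\]
where~$b$ ranges over the flippable elbows of the pipe dreams~$P \in \Pi(w)$, and~$f$ over the elbows of~$P$ weakly north-west of~$b$. We always have~$\rho \le d \max(c) / \min(c)$. If~$c$ weakly decreases along rows and columns, then~$\rho \le d$ whatever the size of the weights.

\begin{theorem}
\label{theo:expansion}
For any such permutation~$w$, any Monge weights~$c$ and any~$X \subseteq \Pi(w)$,
\[
\sum_{\{P,P'\} \in \partial X} \min \big( \Prob(P), \Prob(P') \big) \; \ge \; \frac{\Prob(X) \, (1 - \Prob(X))}{2\rho}.
\]
In particular, $|\partial X| \ge |X|/(4d)$ whenever~$|X| \le |\Pi(w)|/2$.
\end{theorem}

\begin{proof}
Let~$K = \K(w,c)$, let~$\Sigma$ denote the left hand side, and fix~$0 < \theta < 1$. We say that an elbow~$b$ of~$P$ is \defn{thin} at a point~$x$ of the cell of~$P$ if~$a = \Psi(x)$ satisfies~$a_b \le \theta \, g_b(a)$. Below, the constants in~$O(\cdot)$ depend on~$w$ and~$c$, and~$\theta$ tends to~$0$.

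We first estimate the chance of being thin. If~$x$ is uniform in the cell of~$P$, then~$a$ is uniform in a simplex by Theorem~\ref{theo:model}\,(i). It is thus distributed as a positive multiple of~$(\xi_f / c_f)_{f \notin P}$, where the~$\xi_f$ are independent exponential variables of mean~$1$. The elbow~$b$ is thin when
\[
\xi_b \le \frac{\theta}{1-\theta} \sum_{f \ne b} \frac{c_b}{c_f} \, \xi_f,
\]
where~$f$ ranges over the other elbows weakly north-west of~$b$. The density of~$\xi_b$ is at most~$1$, so for a flippable~$b$ this event has probability at most~$\rho\theta/(1-\theta)$. Moreover, two thin elbows force two coordinates of~$a$ to be~$O(\theta)$, which has probability~$O(\theta^2)$.

We now discard from~$K$:
\begin{enumerate}[(1)]
\item its boundary and the points lying in two cells;
\item the points at which at least two elbows are thin;
\item for each flip~$\{P,P'\} \in \partial X$, named so that~$\Prob(P) \le \Prob(P')$, the points of the cell of~$P$ at which the box of~$P' \ssm P$ is thin.
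\end{enumerate}
The discarded proportion of~$K$ is at most~$\theta \rho \Sigma + O(\theta^2)$. Let~$X_1$ consist of the remaining points in the cells indexed by~$X$, and~$X_2$ of all other remaining points.

We claim that~$\dist_K(x,y) \ge \theta/2$ when one of~$x,y$ lies in~$X_1$ and the other in~$X_2$. Let~$P$ and~$P'$ index the cells of~$x$ and~$y$. If~$|P' \ssm P| \ge 2$, then by~(2) some box~$b \in P' \ssm P$ is not thin at~$x$. Otherwise~$\{P,P'\} \in \partial X$, and by~(3) the same conclusion holds after possibly exchanging~$x$ and~$y$. In both cases, $a = \Psi(x)$ and~$a' = \Psi(y)$ satisfy~$a'_b = 0$ and~$g_b(a) \ge a_b > \theta \, g_b(a)$. In particular~$g_b(a) > 0$, and the claim follows from Lemma~\ref{lem:Lipschitz}.

Theorem~\ref{theo:Lovasz} now gives
\[
\theta \rho \Sigma + O(\theta^2) \ge \frac{\theta}{2} \, \big( \Prob(X) - O(\theta) \big) \big( 1 - \Prob(X) - O(\theta) \big).
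\]
We divide by~$\theta$ and pass to the limit. The last sentence of the statement is the case of constant weights.
\end{proof}

\begin{corollary}
Any set~$X$ of at most half of the $k$-triangulations of the $(n+2k)$-gon is joined to its complement by at least~$|X|/(4kn)$ flips.
\end{corollary}

\begin{remark}[Sharpness]
The dependence on~$\rho$ cannot be improved. In Example~\ref{exm:paths} with~$p = 2$, $q$ even and unit weights, the flip graph is a path on~$q$ vertices and~$\rho \le q+1$. For a half of this path, the two sides of the inequality of Theorem~\ref{theo:expansion} are~$1/q$ and~$1/(8\rho)$. For the associahedron itself, a better bound is proved in~\cite{EF}.
\end{remark}

\begin{remark}[Arbitrary weights and subword complexes]
\label{rem:bottleneck}
The Monge condition cannot be dropped. In Example~\ref{exm:paths}, take~$p = q = 2r+1$, and give weight~$8$ to the interior boxes of the square and weight~$1$ to all other boxes. The probability of a path with~$i$ interior boxes is then at most~$8^{-i}$. There are at most~$16^r$ paths, and those through the center have at least~$2r-1$ interior boxes. They thus have total probability at most~$8 \cdot 4^{-r}$. Yet they separate the flip graph into two parts of equal probability, while~$\rho \le 8d$. Repeating each letter as many times as its weight gives a type~$A$ subword complex whose flip graph has expansion exponentially small in~$r$.
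\end{remark}

\part{Three applications}

\section{Random flips}
\label{sec:mixing}

The \defn{flip walk} on~$\Pi(w)$ picks one of the~$d$ elbows of the current pipe dream~$P$ uniformly at random. If this elbow can be flipped, yielding~$P'$, the walk moves to~$P'$ with probability~$\frac{1}{2} \min(1, \Prob(P')/\Prob(P))$. Otherwise it stays at~$P$. This chain is lazy and reversible with respect to~$\Prob$.

\begin{theorem}
\label{theo:mixing}
For Monge weights, the flip walk started at~$P_0$ is within total variation distance~$\varepsilon$ of~$\Prob$ after
\[
\Big\lceil 128 \, d^2 \rho^2 \, \log \frac{1}{\varepsilon \, \Prob(P_0)} \Big\rceil
\]
steps. In particular, the uniform flip walk has mixing time
\begin{itemize}
\item $O(m^{10})$ on the pipe dreams of any permutation of~$\fS_m$;
\item $O((kn)^5)$ on the $k$-triangulations of the $(n+2k)$-gon.
\end{itemize}
\end{theorem}

\begin{proof}
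The stationary flow along a flip~$\{P,P'\}$ is~$\min(\Prob(P), \Prob(P'))/(2d)$. By Theorem~\ref{theo:expansion}, the conductance~$\phi$ of the walk is at least~$1/(8d\rho)$. A lazy reversible chain has spectral gap at least~$\phi^2/2$, so its distance to equilibrium after~$t$ steps is at most~$e^{-t\phi^2/2}/\Prob(P_0)$, see~\cite[Chapters~12 and~13]{LP}. This gives the first claim.

For constant weights, $\rho \le d \le N$ and~$|\Pi(w)| \le 2^N$. For $k$-triangulations, $d = kn$. They are equinumerous with the $k$-tuples of non-crossing Dyck paths of length~$2n$~\cite{Jonsson, SS}, so there are at most~$4^{kn}$ of them.
\end{proof}

\begin{question}
Do random flips also mix in polynomial time on centrally symmetric $k$-triangulations, and on the multi-cluster complexes of the other finite types?
\end{question}

\section{Schubert polynomials}
\label{sec:Schubert}

A \defn{fully polynomial randomized approximation scheme} (FPRAS) returns a given quantity up to a factor~$1 \pm \varepsilon$ with probability at least~$3/4$, in time polynomial in~$1/\varepsilon$ and in the size of the input. M.~Dyer, A.~Frieze and R.~Kannan~\cite{DFK} gave an FPRAS for the volume of a convex body, presented by a membership oracle together with a ball that it contains and a ball that contains it.

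\begin{theorem}
\label{theo:FPRAS}
There is an FPRAS for~$Z(w,c)$, given a permutation~$w$ and rational Monge weights~$c$ written in binary. In particular, there is one for the Schubert polynomial~$\Sch_w(x)$ at any positive rational point~$x$, and for the number of pipe dreams of~$w$.
\end{theorem}

\begin{proof}
By Corollary~\ref{coro:volume}, it suffices to present~$\K(w,c)$ as required. The proof of Proposition~\ref{prop:unimodular} factors~$\Phi$, in polynomial time, into the map~$a \mapsto (g_b(a))_b$, permutations of the coordinates, and at most~$\binom{m}{3}$ involutions that are $3$-Lipschitz for the maximum norm. Hence~$\Phi$ and~$\Phi^{-1}$ can be evaluated exactly in polynomial time, and~$\Phi^{-1}$ is $L$-Lipschitz with~$L = 4 \cdot 3^{\binom{m}{3}}$. A point~$x \in \R^d$ lies in~$\K(w,c)$ if and only if~$a = \Phi^{-1}(0,x)$ is non-negative and~$\langle c, a \rangle \le 1$. This is the membership oracle.

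All coordinates of the points of~$\K(w,c)$ lie between~$0$ and~$1/\min(c)$, which gives the outer ball. For the inner ball, take the pipe dream~$P$ whose rows are left justified, with lengths given by the Lehmer code of~$w$~\cite{BergeronBilley}. Let~$r = 1/(2\sum_b c_b)$. The cube~$[0,2r]^{\Boxes \ssm P} \subset \Cone(P)$ is sent by~$\Phi$ into~$\K(w,c)$. By invariance of domain, the image of its interior is open in~$\R^d$. The image of its boundary stays at distance at least~$r/L$ from the image of its center. So~$\K(w,c)$ contains the ball of radius~$r/L$ around the latter point. All these data have polynomial size. The special cases follow from Example~\ref{exm:Schubert}.
\end{proof}

\section{Reduced words}
\label{sec:words}

Let~$\Red(v)$ be the set of reduced words of a permutation~$v \in \fS_n$ of length~$\ell \ge 1$. In a pipe dream of the permutation~$v^{(k)}$ of Example~\ref{exm:twists}, consider the crosses labeled by~$s_{k+1}, \dots, s_{k+n-1}$. Reading them backwards and subtracting~$k$ from the indices defines a map from~$\Pi(v^{(k)})$ to~$\Red(v)$.

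\begin{lemma}
\label{lem:fibers}
If~$k \ge \ell + \ell(n+\ell)/\varepsilon$, all fibers of this map have size between~$\binom{k}{\ell}$ and~$e^\varepsilon \binom{k}{\ell}$.
\end{lemma}

\begin{proof}
Each of the first~$k$ rows contains all the labels~$s_{k+1}, \dots, s_{k+n-1}$. Placing the letters of a word in distinct such rows gives the lower bound. Conversely, a pipe dream is determined by its word and by the multiset of rows used by the letters. A fiber thus has size at most
\[
\binom{k+n+\ell}{\ell} \le \binom{k}{\ell} \Big( 1 + \frac{n+\ell}{k-\ell} \Big)^\ell \le e^\varepsilon \binom{k}{\ell}. \qedhere
\]
\end{proof}

Say that two distinct reduced words of~$v$ differ by an \defn{exchange} if one is obtained from the other by deleting a letter and inserting a letter.

\begin{theorem}
For arbitrary permutations~$v \in \fS_n$:
\begin{enumerate}[(i)]
\item there is an FPRAS for~$|\Red(v)|$;
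\item a reduced word of~$v$ can be sampled within total variation distance~$\varepsilon$ of the uniform distribution, in time polynomial in~$n$ and~$1/\varepsilon$;
\item the exchange graph on~$\Red(v)$ has edge expansion~$\Omega(n^{-10})$.
\end{enumerate}
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:fibers} with~$\varepsilon/4$ in place of~$\varepsilon$. Then~(i) follows from Theorem~\ref{theo:FPRAS} and~(ii) from Theorem~\ref{theo:mixing}, both applied to~$v^{(k)}$ with unit weights.

For~(iii), take~$k = \ell(n+\ell+1)$. The fibers have size between~$M := \binom{k}{\ell}$ and~$3M$, and the pipe dreams of~$v^{(k)}$ have~$d = kn + \binom{n}{2} - \ell = O(n^5)$ elbows. Let~$X$ contain at most half of the reduced words. Both its preimage and the complement of its preimage have at least~$M|X|$ elements. By Theorem~\ref{theo:expansion}, at least~$M|X|/(4d)$ flips join them. Each of these flips projects to an exchange leaving~$X$, and each exchange is the projection of at most~$3Md$ flips. Hence at least~$|X|/(12d^2)$ exchanges leave~$X$.
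\end{proof}

\begin{question}
Commutations and braid moves are particular exchanges. Do they suffice to obtain an inverse polynomial expansion?
\end{question}

\end{document}
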